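\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathsf{T}}
\DontPrintSemicolon

\title{Fully dynamic all-pairs reachability and distances:\\ polylogarithmic queries below the quadratic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to maintain reachability and distances between all pairs of nodes of a graph under insertions and deletions of edges. The known algorithms with polylogarithmic query time spend time $n^2$ per update, up to logarithmic factors. This has been so since the 1990s, even for reachability, and even if the update time is amortized.

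Our main result is a randomized algorithm for directed graphs with polylogarithmic query time and worst-case update time $n^2/2^{\sqrt{\log n/\log\log n}}$. More generally, for small $\eps$ it has worst-case update time $O(n^{2-\eps})$ and query time $n^{O(\eps^2\log^2(1/\eps))}\log^{O(1)}n$, where the classical trade-off has query time $n^{\eps}$. It reports reachability, and exact distances up to $n^\eps$, against an adaptive online adversary. We obtain the same bounds for $(1+\delta)$-approximate all-pairs distances in fully dynamic unweighted undirected graphs, and for exact all-pairs distances in real-weighted directed graphs under insertions. All results follow from a new data structure for the entries of a thin matrix product, whose analysis is elementary.
\end{abstract}

\section{Introduction}

A fully dynamic algorithm for all-pairs shortest paths (APSP) processes changes to a graph with $n$ nodes and answers distance queries between the changes. One would like a query to cost about as much as a table lookup. The obvious way to achieve this is to keep the distance matrix up to date. Demetrescu and Italiano~\cite{DI04} do so in amortized time $\tilde O(n^2)$ per update,\footnote{$\tilde O(\cdot)$ suppresses factors polylogarithmic in $n$.} and a line of work that includes Thorup~\cite{Tho05}, Abraham, Chechik and Krinninger~\cite{ACK17} and Mao~\cite{Mao24} has brought the worst-case update time down to $\tilde O(n^{2.5})$.

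This approach cannot go below $n^2$, since a single edge can change a constant fraction of the matrix. But nothing forces an algorithm to store the matrix, as is pointed out in~\cite{ACK17}. Is quadratic update time the price of fast queries, or only the price of writing the answers down? We show that it is not the price of polylogarithmic queries. Our algorithm is correct against an \emph{adaptive online adversary}, who sees all earlier answers but not the random choices of the algorithm.

\begin{theorem}\label{thm:main}
Let $c\ge1$ be a constant and let $\eps>0$ be smaller than a suitable absolute constant; $\eps$ may depend on $n$. There is a randomized algorithm for directed graphs with positive integer weights that, after polynomial preprocessing, handles edge insertions and deletions with
\[
\text{worst-case update time } O(n^{2-\eps})\qquad\text{and}\qquad\text{query time } n^{O(\eps^2\log^2(1/\eps))}\log^{O(1)}n .
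\]
A query $(u,v)$ reports whether $u$ can reach $v$, and returns the distance from $u$ to $v$ if it is at most $n^\eps$. With probability at least $1-1/n^c$, all answers are correct throughout a sequence of $n^c$ updates chosen by an adaptive online adversary.

In particular, the query time is polylogarithmic for an update time of $O\big(n^2/2^{\sqrt{\log n/\log\log n}}\big)$.
\end{theorem}

To our knowledge, this is the first algorithm for fully dynamic transitive closure that has polylogarithmic query time and beats $n^2$ by more than a polylogarithmic factor. The quadratic bound goes back to King and Sagert~\cite{KS99} and King~\cite{Kin99}. For constant $\eps$, the classical algebraic algorithms~\cite{DI00,San04} pay for an update time of $n^{2-\eps}$ with a query time of $n^\eps$. Our query exponent is nearly quadratic in $\eps$.

The new ingredient is Theorem~\ref{thm:thin}. It preprocesses two $n\times n^\eps$ matrices $X$ and $Y$ in time $O(n^{2-\eps})$ and then returns any entry of $XY^\T$ within the query time above. It builds on the recent work of Alman and Vassilevska Williams~\cite{AV26}, which we discuss in Section~\ref{sec:related}.

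\subsection{Additional results}

In Section~\ref{sec:real} we treat exact distances of any size in directed graphs with \emph{real weights}. We obtain the time bounds of Theorem~\ref{thm:main} for edge insertions and weight decreases. With polylogarithmic query time, this improves on the folklore $O(n^2)$ bound.

In Section~\ref{sec:undirected} we remove the bound $n^\eps$ on the distances for \emph{unweighted undirected} graphs, at the cost of a factor $1+\delta$ in the answers. This gives a fully dynamic approximate APSP algorithm with the same time bounds.

\subsection{Comparison with maintaining the matrix}

Algorithms that maintain the matrix remain better in some respects. They support updates of whole nodes, whereas we update one edge at a time. Node updates can encode online matrix-vector multiplication~\cite{HKNS15}, which is a separate question. They also handle arbitrary weights together with arbitrary deletions. Our results do not cover this combination, so they do not supersede~\cite{DI04,ACK17,Mao24}. Finally, we do not reach a polynomial saving and a polylogarithmic query time simultaneously. The saving that we get for polylogarithmic queries is of the kind obtained by Williams for static APSP~\cite{Wil14}.

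\subsection{Related work}\label{sec:related}

\paragraph{Fully dynamic algorithms.}
For weighted APSP under node updates, the worst-case bound $\tilde O(n^{2+3/4})$ of~\cite{Tho05} was improved to randomized $\tilde O(n^{2+2/3})$ in~\cite{ACK17} and to randomized $\tilde O(n^{2.5})$ in~\cite{Mao24}. For deterministic algorithms see~\cite{PW20,CZ23}. Sankowski~\cite{San04} maintains the transitive closure in worst-case time $O(n^2)$ with constant query time.

Subquadratic update times with polynomial query times are known for reachability~\cite{DI00,San04} and for unweighted distances~\cite{San05,BN19}. These algorithms store a matrix inverse as an explicit matrix plus a low-rank correction, and evaluate the correction at query time. We use the same representation and change only the way the correction is evaluated. Van den Brand, Nanongkai and Saranurak~\cite{BNS19} showed that the classical trade-off for reachability is optimal under their hinted matrix-vector conjectures.

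\paragraph{Thin matrix products.}
Alman and Vassilevska Williams~\cite{AV26} refuted the APSP and 3SUM hypotheses, and also the hinted conjectures for thin hints; see~\cite{Maj26,SY26} for subsequent work. They preprocess an $n\times t\times n$ product, for $t$ a small power of $n$, in time $n^2/t^{\Omega(1)}$ and return an entry in time $t^{1-\Omega(1)}$. This already improves the classical dynamic trade-off. However, the saving and the query time in these bounds are both powers of $t$. We know of no way to derive Theorem~\ref{thm:main} from them.

We take from~\cite{AV26} the idea of writing an entry as a sum of products shared with other entries, corrected by a few products of its own. They start from an identity of Sch\"onhage~\cite{Sch81}. In Fourier form, that identity gives each block of the matrix its own coordinate axis, so the number of blocks that share products is linear in the number of coordinates. Our identity (Claim~\ref{clm:identity}) uses nearly orthogonal directions in place of axes, and the number becomes exponential. Similar geometry appears in the Ruzsa--Szemer\'edi graphs of Alon, Moitra and Sudakov~\cite{AMS12}, and summing along lines is familiar from locally decodable codes.

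\section{Preliminaries}\label{sec:prelim}

The node set is fixed and has size $n$, which we assume to be sufficiently large. We write $d(u,v)$ for the distance from $u$ to $v$ in the current graph. Logarithms are to base $2$. We use the word RAM with words of $\Theta(\log n)$ bits, so arithmetic modulo a prime of size $n^{O(1)}$ takes constant time. Real weights are only added, subtracted and compared.

Put
\[
q_\eps=n^{\eps^2\log^2(1/\eps)}\log n\qquad\text{and}\qquad \eps_1=\frac1{\sqrt{\log n\log\log n}} .
\]
All our query times have the form $q_\eps^{O(1)}$ with an absolute constant in the exponent. This form is preserved when $\eps$ is multiplied by a constant. We have $q_{\eps_1}\le\log^2n$ and $n^{\eps_1}=2^{\sqrt{\log n/\log\log n}}$. Hence the case $\eps=\eps_1$ of each of our statements implies the cases $\eps<\eps_1$, as well as the last sentence of Theorem~\ref{thm:main}. So we assume $\eps\ge\eps_1$ from now on. Then $n^\eps$ exceeds every fixed power of $\log n$. Since $\eps$ is small, each bound of the form $q_\eps^{O(1)}$ that occurs below is at most $n^\eps$.

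Our first tool is a large family of sign vectors that are nearly orthogonal on every prefix. For $z\in\{-1,1\}^m$ and $1\le\beta\le m$, let $z^{(\beta)}$ be $z$ with all coordinates after the first $\beta$ set to zero. Note that $\langle z^{(\beta)},z\rangle=\beta$.

\begin{lemma}\label{lem:directions}
Let $m\ge384$ be a multiple of $128$ and let $L=2^{m/128}$. In time $O(2^mLm)$ one can find vectors $z_g\in\{-1,1\}^m$, $g\in\Z_L$, such that $|\langle z_f^{(\beta)},z_g\rangle|\le m/8$ for all $f\ne g$ and all $1\le\beta\le m$.
\end{lemma}

\begin{proof}
Say that $z$ and $z'$ conflict if $|\langle z^{(\beta)},z'\rangle|>m/8$ for some $\beta$. This relation is symmetric, and every vector conflicts with itself. For fixed $z$ and uniformly random $z'$, these inner products form a simple random walk. By the maximal form of Hoeffding's inequality, a conflict has probability at most $2e^{-m/128}$.

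Scan all of $\{-1,1\}^m$, keep each vector that conflicts with no vector kept so far, and stop when $L$ have been kept. If fewer were kept, every vector would conflict with one of them. This is impossible because $L\cdot2e^{-m/128}\le2(2/e)^3<1$.
\end{proof}

Our second tool turns a static data structure into a dynamic one with worst-case bounds. It applies both to fields and to the $(\min,+)$ semiring. In the latter, ``sum'' means minimum, ``product'' means addition, and ``zero'' means $\infty$. A \emph{product oracle of width $t$} preprocesses two $n\times t$ matrices $X,Y$ and returns entries of $XY^\T$. An \emph{update of width $k$} to an $n\times n$ matrix adds to it a product $X'Y'^{\T}$ of two given $n\times k$ matrices.

\begin{lemma}\label{lem:rolling}
Suppose there is a product oracle of width $k\tau$, $\tau\le n$, with preprocessing time $P$ and query time $Q$. Then an $n\times n$ matrix can be maintained under updates of width $k$ with worst-case update time $O(P+nk\tau+n^2Q/\tau)$, and entries can be read in time $O(Q)$.
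\end{lemma}

\begin{proof}
We store the matrix as $M_0+XY^\T$, with $M_0$ explicit and an oracle for $XY^\T$. Initially $X$ and $Y$ are zero. The columns of $X$ and $Y$ form $\tau$ slots of $k$ columns each. The rows are divided into $\tau$ groups of at most $\lceil n/\tau\rceil$ rows.

An update whose number is $e$ modulo $\tau$ has two steps. First, we query all entries of $XY^\T$ in the rows of group $e$, add them to $M_0$, and set these rows of $X$ to zero. This does not change the represented matrix. Slot $e$ was last written $\tau$ updates ago, if at all, and every group has been cleared since. So slot $e$ of $X$ is now zero. Second, we write $X'$ and $Y'$ into slot $e$ and rebuild the oracle.
\end{proof}

Our third tool is Sankowski's reduction from graphs to matrices. We include the proof, since we need it in a black-box form.

\begin{lemma}[\cite{San04,San05}]\label{lem:graph}
Let $2\le h\le n/2$ and let $p\ge n^{2c+5}$ be a prime of size $n^{O(1)}$. Suppose that a matrix over $\F_p$ can be maintained under updates of width $h+1$ with worst-case update time $U$ and query time $Q$. Then reachability and distances up to $h$ can be maintained under edge insertions and deletions with worst-case update time $O(hU+nhQ+nh^2)$ and query time $O(Q\log h)$. The error guarantee is that of Theorem~\ref{thm:main}.
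\end{lemma}

\begin{proof}
Whenever an edge $(i,j)$ appears, give it a uniformly random label $\lambda_{ij}\in\F_p$. Let $w(i,j)$ be its weight. Let $A$ have entries $\lambda_{ij}$, and let $A_\xi$ have entries $\lambda_{ij}\xi^{w(i,j)}$ in the ring $\F_p[\xi]/(\xi^{h+1})$. Both are zero on non-edges. We maintain $(I-A)^{-1}$ and the $h+1$ coefficient matrices of
\[
M=(1-\xi)^{-1}(I-A_\xi)^{-1}.
\]
They are computed directly for the initial graph.

View the labels as variables. As a power series, $(I-A)^{-1}_{uv}$ is the sum, over all walks from $u$ to $v$, of the product of the labels on the walk. The coefficient of $\xi^k$ in $M_{uv}$ is the same sum over walks of length at most $k$. The monomial of a simple path arises from no other walk. So the first expression is nonzero exactly when $u$ reaches $v$, and the second exactly when $d(u,v)\le k$. A query is answered by one lookup and a binary search over $k$.

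Suppose entry $(i,j)$ of a matrix $A'$ increases by $\gamma$, and let $W=(I-A')^{-1}$. By the Sherman--Morrison formula, $W$ increases by
\[
\frac{\gamma}{1-\gamma W_{ji}}\,(We_i)(e_j^\T W).
\]
For $A'=A$ this is an update of width one, and the denominator is nonzero if the new matrix $I-A$ is invertible. For $A'=A_\xi$ the denominator is a unit, as $\xi$ divides $\gamma$. Hence $M$ increases by $xy^\T$ for two vectors $x,y$ of polynomials. We obtain them from one row and one column of $M$ in time $O(nhQ+nh^2)$. Each coefficient matrix of $M$ then receives an update of width at most $h+1$.

For a fixed graph, correctness requires that at most $n^3$ nonzero polynomials of degree at most $n$ do not vanish at the labels. These are $\det(I-A)$, the nonzero entries of the adjugate of $I-A$, and the nonzero coefficients of $M$. Consider the sequence of graphs that the adversary produces when it receives correct answers. This sequence does not depend on the labels. By the Schwartz--Zippel lemma, with probability at least $1-2n^{c+4}/p\ge1-1/n^c$ none of the polynomials vanishes for any of its at most $n^c+1$ graphs. In that event the actual execution follows this sequence and makes no error.
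\end{proof}

\section{Fast queries to a thin matrix product}\label{sec:thin}

In this section we construct the product oracle.

\begin{theorem}[Product oracle]\label{thm:thin}
Let $\F$ be a field, let $\eps>0$ be smaller than a suitable absolute constant, and let $X,Y\in\F^{n\times t}$ with $t\le n^\eps$. Algorithm~\ref{alg:pre} computes a data structure in time $O(n^{2-\eps})$ from which Algorithm~\ref{alg:query} returns any entry of $XY^\T$ in time $q_\eps^{O(1)}$. Both algorithms are deterministic. Field operations are counted at unit cost.
\end{theorem}

Theorem~\ref{thm:main} follows. Set $h=\lfloor n^\eps\rfloor$, $k=h+1$ and $\tau=\lceil n^{3\eps}\rceil$, so that $k\tau\le n^{5\eps}$. Theorem~\ref{thm:thin} with parameter $5\eps$ gives $P=O(n^{2-5\eps})$ and $Q=q_\eps^{O(1)}\le n^\eps$. Lemma~\ref{lem:rolling} gives $U=O(n^{2-2\eps})$, and Lemma~\ref{lem:graph} gives the update time $O(n^{2-\eps})$.

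We first describe the oracle, then prove that it is correct, and finally bound its running time.

\subsection{Algorithm description}

An \emph{instance} of \emph{size} $n'$ and \emph{width} $t'$ is a pair $(X,Y)$ of $n'\times t'$ matrices, and its \emph{area} is $n'^2$. The basic step splits an instance into smaller instances of two kinds, called \emph{private} and \emph{shared}. Both kinds have at most half the width. The private instances together have the same area as the original, while the shared ones have only a tiny fraction of it. An entry of the original product is a combination of one private entry and a few shared entries. We repeat the step until either the width is small enough to compute an entry on demand, or the area is small enough to compute all entries in advance.

\paragraph{Parameters.}
Let $m$ be the largest multiple of $128$ with $m\log m\le1/(40\eps)$. Then $m\log m=\Theta(1/\eps)$ and $m\le1/\eps\le\log n$. As $\eps$ is small, $m$ exceeds any absolute constant that we need. Take $L=2^{m/128}$ and the vectors $z_g$ from Lemma~\ref{lem:directions}.

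Let $a$ be a prime with $2m<a\le8m$ that differs from the characteristic of $\F$. It exists by Bertrand's postulate, which gives two primes in this range. We compute in the ring
\[
R=\F[\omega]/(1+\omega+\dots+\omega^{a-1}),
\]
which contains $\F$. An operation in $R$ costs $O(a^2)$ field operations. In $R$, the element $a$ is invertible, $\omega^a=1$, and
\begin{equation}\label{eq:orth}
\sum_{s\in\Z_a}\omega^{\alpha s}=0\qquad\text{for every nonzero }\alpha\in\Z_a .
\end{equation}
We use two sets of frequencies,
\[
B=\{m/8+1,\dots,m\}\qquad\text{and}\qquad J=\{-m/8,\dots,m/8\}.
\]
Their elements are distinct modulo $a$, so we also regard them as disjoint subsets of $\Z_a$. We write $b=|B|=7m/8$ and note that $|J|\le b/3$.

Let $H=\{x\in\Z_a^m: x_1=0\}$. For each $g$, every $x\in\Z_a^m$ has a unique representation $x=\pi_g(x)+sz_g$ with $\pi_g(x)\in H$ and $s\in\Z_a$. Thus $H$ indexes the lines in direction $z_g$. Finally, set
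\[
N=L|H|=La^{m-1},\qquad D=\lceil\eps\log n\rceil,\qquad \kappa=\lceil1024D/m\rceil .
\]
We have $N\le m^{2m}$ and $D\le2\eps\log n$, and therefore
\begin{equation}\label{eq:blowup}
N^D\le 2^{4\eps\, m\log m\log n}\le n^{1/10}.
\end{equation}

\paragraph{Splitting an instance.}
Let $(X,Y)$ be an instance over $R$ whose size $n'$ is divisible by $N$ and whose width is $t'\ge b^2$. Pad it with zero columns to width $b^2r$, where $r=\lceil t'/b^2\rceil$. Divide the rows into $N$ equal parts indexed by $(g,x_0)\in\Z_L\times H$, and the columns into $b^2$ equal parts indexed by $(\alpha,\beta)\in B^2$. This cuts $X$ and $Y$ into blocks $X[g,x_0;\alpha,\beta]$ and $Y[g,x_0;\alpha,\beta]$ of dimensions $(n'/N)\times r$.

For $\sigma\in\Z_L$ and $x,y\in\Z_a^m$ define
\begin{align}
U(x,y)&=\sum_{f\in\Z_L}\ \sum_{\alpha,\beta\in B}\omega^{\langle z_f^{(\alpha)},x\rangle+\langle z_f^{(\beta)},y\rangle}\;X[f,\pi_f(x);\alpha,\beta],\label{eq:U}\\
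V_\sigma(x,y)&=\sum_{f\in\Z_L}\ \sum_{\alpha,\beta\in B}\omega^{-\langle z_f^{(\alpha)},x\rangle-\langle z_f^{(\beta)},y\rangle}\;Y[f+\sigma,\pi_f(y);\alpha,\beta].\label{eq:V}
\end{align}
The \emph{shared instances} are the pairs $(U(x,y),V_\sigma(x,y))$, one for each $(\sigma,x,y)$.

The product $XY^\T$ consists of $N^2$ square blocks, indexed by \emph{positions} $\mathbf p=(g,x_0,g',y_0)$. For such a position let $\sigma=g'-g$, and for $s,s'\in\Z_a$ put
\[
U_{\mathbf p}(s,s')=U(x_0+sz_g,\;y_0+s'z_g),\qquad V_{\mathbf p}(s,s')=V_\sigma(x_0+sz_g,\;y_0+s'z_g).
\]
Each pair $(U_{\mathbf p}(s,s'),V_{\mathbf p}(s,s'))$ is a shared instance. For $\alpha,\beta\in\Z_a$ define the Fourier coefficients
\[
\hat U_{\mathbf p}(\alpha,\beta)=\frac1{a^2}\sum_{s,s'}\omega^{-\alpha s-\beta s'}U_{\mathbf p}(s,s'),\qquad
\hat V_{\mathbf p}(\alpha,\beta)=\frac1{a^2}\sum_{s,s'}\omega^{\alpha s+\beta s'}V_{\mathbf p}(s,s').
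\]
The \emph{private instance} of $\mathbf p$ is $(X_{\mathbf p},Y_{\mathbf p})$. Here $X_{\mathbf p}$ consists of the matrices $\hat U_{\mathbf p}(\alpha,\beta)$ with $(\alpha,\beta)\in J^2$ placed side by side, and $Y_{\mathbf p}$ consists of the matrices $\hat V_{\mathbf p}(\alpha,\beta)$ in the same order.

The idea is that \eqref{eq:U} and \eqref{eq:V} superimpose $L$ parts of each matrix. Along lines in direction $z_g$, the part with $f=g$ oscillates with the high frequencies $B$. Every other part has only the low frequencies $J$ in one of the two variables. This will confine all unwanted terms to the small set $J^2$.

\paragraph{Preprocessing.}
We pad the input with zero rows to a size $\bar n\le2n$ that is divisible by $N^D$, which is possible by~\eqref{eq:blowup}. We then split recursively. Each instance remembers the number $\ell$ of shared instances on the path that leads to it, itself included. An instance of width less than $b^2$ is simply stored. A wider instance with $\ell=\kappa$ is multiplied out. All other instances are split. Algorithm~\ref{alg:pre} gives the pseudocode; the first call has $\ell=0$.

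\begin{algorithm}[ht]
\caption{$\textsc{Preprocess}(X,Y,\ell)$}\label{alg:pre}
\uIf{the width of $(X,Y)$ is less than $b^2$}{store $X$ and $Y$\;}
\uElseIf{$\ell=\kappa$}{compute $XY^\T$ by the schoolbook method and store it\;}
\Else{
\lForEach{position $\mathbf p$}{$\textsc{Preprocess}(X_{\mathbf p},Y_{\mathbf p},\ell)$}
\lForEach{$(\sigma,x,y)\in\Z_L\times\Z_a^m\times\Z_a^m$}{$\textsc{Preprocess}(U(x,y),V_\sigma(x,y),\ell+1)$}
}
\end{algorithm}

\paragraph{Queries.}
A query descends the recursion tree. At an instance that was split, it continues in one private child and in $a^2$ shared children, as shown in Algorithm~\ref{alg:query}.

\begin{algorithm}[ht]
\caption{$\textsc{Entry}((X,Y),i,j)$}\label{alg:query}
\lIf{$X$ and $Y$ are stored}{\Return the inner product of row $i$ of $X$ and row $j$ of $Y$}
\lIf{$XY^\T$ is stored}{\Return its entry $(i,j)$}
Let $\mathbf p$ be the position of the block containing $(i,j)$, and $(i',j')$ the place within the block\;
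\Return $a^{-2}\sum_{s,s'\in\Z_a}\textsc{Entry}\big((U_{\mathbf p}(s,s'),V_{\mathbf p}(s,s')),i',j'\big)-\textsc{Entry}\big((X_{\mathbf p},Y_{\mathbf p}),i',j'\big)$\;
\end{algorithm}

\subsection{Correctness}

We first show that the last line of Algorithm~\ref{alg:query} is right.

\begin{claim}\label{clm:identity}
The block of $XY^\T$ at position $\mathbf p=(g,x_0,g',y_0)$ equals
\[
\frac1{a^2}\sum_{s,s'\in\Z_a}U_{\mathbf p}(s,s')V_{\mathbf p}(s,s')^\T\;-\;X_{\mathbf p}Y_{\mathbf p}^\T .
\]
\end{claim}

\begin{proof}
We omit the subscript $\mathbf p$ on $\hat U$ and $\hat V$. Expanding the definitions and using~\eqref{eq:orth} gives Parseval's identity,
\begin{equation}\label{eq:parseval}
\frac1{a^2}\sum_{s,s'\in\Z_a}U_{\mathbf p}(s,s')V_{\mathbf p}(s,s')^\T=\sum_{\alpha,\beta\in\Z_a}\hat U(\alpha,\beta)\hat V(\alpha,\beta)^\T .
\end{equation}
Substitute $x=x_0+sz_g$ and $y=y_0+s'z_g$ in~\eqref{eq:U} and~\eqref{eq:V}. We determine the contribution of each index $f$ to the Fourier coefficients.

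First let $f=g$. Then $\pi_g(x)=x_0$, $\pi_g(y)=y_0$ and $\langle z_g^{(\alpha)},z_g\rangle=\alpha$. Writing $\phi_{\alpha\beta}=\omega^{\langle z_g^{(\alpha)},x_0\rangle+\langle z_g^{(\beta)},y_0\rangle}$, the terms with $f=g$ in $U_{\mathbf p}(s,s')$ and in $V_{\mathbf p}(s,s')$ are
\[
\sum_{\alpha,\beta\in B}\omega^{\alpha s+\beta s'}\phi_{\alpha\beta}\,X[g,x_0;\alpha,\beta]
\qquad\text{and}\qquad
\sum_{\alpha,\beta\in B}\omega^{-\alpha s-\beta s'}\phi_{\alpha\beta}^{-1}\,Y[g',y_0;\alpha,\beta].
\]
So for $(\alpha,\beta)\in B^2$ they contribute $\phi_{\alpha\beta}X[g,x_0;\alpha,\beta]$ to $\hat U(\alpha,\beta)$ and $\phi_{\alpha\beta}^{-1}Y[g',y_0;\alpha,\beta]$ to $\hat V(\alpha,\beta)$. They contribute nothing outside $B^2$.

Now let $f\ne g$. In~\eqref{eq:U} the block of $X$ does not depend on $y$. Hence each term depends on $s'$ only through a factor $\omega^{es'}$, where $e$ is the inner product of a prefix of $z_f$ with $z_g$. By Lemma~\ref{lem:directions}, $e\in J$. By~\eqref{eq:orth}, these terms contribute to $\hat U(\alpha,\beta)$ only if $\beta\in J$. Symmetrically, in~\eqref{eq:V} the block of $Y$ does not depend on $x$. Each term depends on $s$ only through a factor $\omega^{-es}$ with $e\in J$, so these terms contribute to $\hat V(\alpha,\beta)$ only if $\alpha\in J$.

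We can now evaluate the right-hand side of~\eqref{eq:parseval}. If $(\alpha,\beta)\in B^2$, then neither $\alpha$ nor $\beta$ lies in $J$. Only $f=g$ contributes, and the summand is $X[g,x_0;\alpha,\beta]\,Y[g',y_0;\alpha,\beta]^\T$. These summands add up to the block of $XY^\T$ at position $\mathbf p$. If $(\alpha,\beta)\notin B^2$, then $\hat U(\alpha,\beta)=0$ unless $\beta\in J$, and $\hat V(\alpha,\beta)=0$ unless $\alpha\in J$. So the remaining summands vanish outside $J^2$, and they add up to $X_{\mathbf p}Y_{\mathbf p}^\T$.
\end{proof}

Next we check that the recursion is well defined.

\begin{claim}\label{clm:split}
Splitting an instance of size $n'$ and width $t'$ produces $N^2$ private instances and $\rho N^2$ shared instances, where $\rho=a^2/L\le2^{-m/256}$. All have size $n'/N$ and width at most $t'/2$. The recursion has depth at most $D$, and every instance that is split has size divisible by $N$.
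\end{claim}

\begin{proof}
There are $N^2=L^2a^{2m-2}$ positions and $La^{2m}=\rho N^2$ shared instances. As $m$ is large, $\rho\le64m^22^{-m/128}\le2^{-m/256}$. Since $t'\ge b^2$, we have $r\le2t'/b^2$. A shared instance has width $r$, and a private one has width $|J|^2r\le2t'/9$.

An instance at depth $i$ thus has width at most $t/2^i\le2^{D-i}$, so it is split only if $i<D$. Its size $\bar n/N^i$ is then divisible by $N$.
\end{proof}

By Claim~\ref{clm:identity} and induction from the leaves, Algorithm~\ref{alg:query} returns the requested entry of every instance in the tree. At the root, this entry lies in $\F\subseteq R$.

\subsection{Running time}

The \emph{pattern} of an instance is the word that records, for each step on the path from the root, whether the step leads to a private or to a shared child. A pattern has length at most $D$ and contains at most $\kappa$ shared steps.

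\begin{claim}\label{clm:pretime}
The preprocessing takes time $O(n^{2-\eps})$.
\end{claim}

\begin{proof}
Finding the vectors $z_g$ takes time $O(2^mLm)=O(N)$.

Consider splitting an instance of size $n'$ and width $t'$. By Claim~\ref{clm:split}, its children have at most $2N^2\cdot(n'/N)\,t'$ matrix entries in total. Each is a linear combination of at most $La^2b^2$ entries of the parent, and is computed in time $Lm^{O(1)}=O(N)$. So the split takes time $O(N^2n't')$. There are at most $(2N^2)^i$ instances at depth $i$, each of size $\bar n/N^i$. Using~\eqref{eq:blowup}, all splits together take time
\[
O\Big(\sum_{i<D}(2N^2)^i\cdot N^2\cdot\frac{\bar n}{N^i}\cdot t\Big)=O(2^DN^{D+1}nt)=O(n^{1.2+2\eps}).
\]

It remains to account for the instances that are multiplied out. By Claim~\ref{clm:split}, passing to all private children preserves the total area, and passing to all shared children multiplies it by $\rho$. So the instances with a given pattern containing $\kappa$ shared steps have total area $\rho^\kappa\bar n^2\le2^{-4D}\bar n^2$. There are fewer than $2^{D+1}$ patterns. Each entry takes $O(ta^2)$ field operations, where $t\le2^D$ and $a^2=O(\log^2n)=O(2^D)$. The total is $O(2^{-D}n^2)=O(n^{2-\eps})$.
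\end{proof}

\begin{claim}\label{clm:querytime}
A query takes time $q_\eps^{O(1)}$.
\end{claim}

\begin{proof}
For a pattern with $i$ shared steps, the query makes at most $a^{2i}\le a^{2\kappa}$ calls to instances with this pattern. Since $D/m\le\kappa$, the number of patterns is at most
\[
(D+1)\sum_{i\le\kappa}\binom Di\le(D+1)\,m^\kappa\Big(1+\frac1m\Big)^{D}\le(D+1)(em)^\kappa .
\]
A call takes time $m^{O(1)}$ apart from its recursive calls, because stored pairs of matrices have width less than $b^2$. The query time is therefore $(D+1)\,m^{O(\kappa)}$.

From $m\log m=\Theta(1/\eps)$ we get $(\log m)/m=O(\eps\log^2(1/\eps))$. Together with $m\le\log n$, this gives
\[
\kappa\log m=O\Big(\frac{D\log m}{m}+\log m\Big)=O\big(\eps^2\log^2(1/\eps)\log n+\log\log n\big)=O(\log q_\eps).\qedhere
\]
\end{proof}

This completes the proof of Theorem~\ref{thm:thin}, and hence of Theorem~\ref{thm:main}.

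\section{Extensions and Additional Results}

In this section $c$ and $\eps$ are as in Theorem~\ref{thm:main}.

\subsection{Real edge weights}\label{sec:real}

We extend the product oracle to the $(\min,+)$ semiring. The reduction combines three standard devices: Fredman's rearrangement of comparisons~\cite{Fre76}, Matou\v sek's bucketing for dominance counting~\cite{Mat91}, and the search for a minimum in random order (see~\cite{Cha99}).

\begin{lemma}\label{lem:minplus}
Matrices $X,Y\in(\mathbb R\cup\{\infty\})^{n\times t}$ with $t\le n^\eps$ can be preprocessed in time $O(n^{2-\eps})$ so that $\min_k(X_{ik}+Y_{jk})$ can be returned for any $(i,j)$. The answers are always correct. With probability at least $1-1/n^{c}$, all queries take time $q_\eps^{O(1)}$.
\end{lemma}

\begin{proof}
Let $w$ be the largest absolute value of a finite entry. Replace $\infty$ by $3w+1$, and interpret answers above $2w$ as $\infty$. Apply one uniformly random permutation to the columns of both matrices. For a pair $(i,j)$, say that $k'$ \emph{beats} $k$ if $X_{ik'}+Y_{jk'}<X_{ik}+Y_{jk}$, that is, if
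\[
X_{ik'}-X_{ik}<Y_{jk}-Y_{jk'}.
\]
For each ordered pair $k\ne k'$, sort the $n$ left-hand sides together with the $n$ right-hand sides, placing right-hand sides first in case of ties. Then $k'$ beats $k$ exactly when the item of $i$ precedes the item of $j$. Cut each sorted list into $K=\lceil n^{5\eps}\rceil$ consecutive buckets of size at most $\lceil2n/K\rceil$.

Call $(i,j)$ \emph{exceptional} if its two items share a bucket in some list. There are $O(t^2n^2/K)$ exceptional pairs. We enumerate them, compute their answers directly, and store these in a balanced search tree. This takes time $O((t+\log n)\,t^2n^2/K)=O(n^{2-2\eps})$.

For any other pair, the indicator that $k'$ beats $k$ equals
\[
\sum_{e=1}^K[\text{the item of $i$ is in bucket $e$}]\cdot[\text{the item of $j$ is in a bucket after $e$}].
\]
Let $C_{k,l}(i,j)$ be the sum of these expressions over all $k'\le l$ with $k'\ne k$. The matrix $C_{k,l}$ is a product of two $0/1$ matrices of width at most $tK\le n^{7\eps}$. For each of the $t^2$ pairs $(k,l)$ we build the oracle of Theorem~\ref{thm:thin}, with parameter $7\eps$, over a prime field with more than $t$ elements. This takes time $O(n^{2-5\eps})$ in total.

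To answer a query that is not exceptional, start with $k=1$. While $C_{k,t}(i,j)>0$, find by binary search the smallest $l$ with $C_{k,l}(i,j)>0$, and set $k=l$. At the end nothing beats $k$, so $k$ attains the minimum.

The indices visited are the strict prefix minima of the sequence $(X_{ik}+Y_{jk})_k$. Breaking ties by the original column order can only increase their number. After doing so, the events that the $l$-th element is a prefix minimum are independent and have probability $1/l$. By a Chernoff bound and a union bound, with probability at least $1-1/n^c$ every pair $(i,j)$ has $O(\log n)$ prefix minima. A query then makes $O(\log^2n)$ oracle calls.
\end{proof}

\begin{theorem}\label{thm:real}
Consider a directed graph with real weights and no negative cycles that undergoes edge insertions and weight decreases. After polynomial preprocessing, exact distances between all pairs can be maintained with worst-case update time $O(n^{2-\eps})$ and query time $q_\eps^{O(1)}$. The answers are always correct. With probability at least $1-1/n^c$, the time bounds hold throughout a sequence of $n^c$ updates chosen by an adaptive online adversary.
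\end{theorem}

\begin{proof}
If an edge $(i,j)$ is inserted with weight $w$, or its weight drops to $w$, then $d(u,v)$ becomes $\min\{d(u,v),\,d(u,i)+w+d(j,v)\}$. This is a $(\min,+)$ update of width one, and its two vectors are obtained by $2n$ queries.

Apply Lemma~\ref{lem:rolling} with $k=1$ and $\tau=\lceil n^{2\eps}\rceil$. For the oracle use Lemma~\ref{lem:minplus} with parameters $3\eps$ and $2c+1$. The update time is $O(n^{2-3\eps}+n^{2-2\eps}q_\eps^{O(1)})=O(n^{2-\eps})$. Each rebuild draws a fresh permutation after its input has been fixed, so a union bound over the rebuilds applies to an adaptive adversary.
\end{proof}

\subsection{Undirected graphs}\label{sec:undirected}

In an unweighted undirected graph, a long distance can be estimated from sampled nodes near its two ends; this approach is also used in~\cite{BN19}. Our queries are cheap enough that we can rebuild the whole structure on the sampled nodes after each update. We need the following static result of Dor, Halperin and Zwick~\cite{DHZ00}. Given an unweighted undirected graph on $\nu\le n$ nodes, one can compute in time $\tilde O(\nu^2)$ estimates of all distances that are never too small and are too large by at most $\eta=O(\log n)$.

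\begin{theorem}\label{thm:undirected}
Let $1/\log n\le\delta\le1$. For unweighted undirected graphs under edge insertions and deletions, there is an algorithm with worst-case update time $O(n^{2-\eps})$ and query time $q_\eps^{O(1)}$ that returns, for any $u$ and $v$, a value between $d(u,v)$ and $(1+\delta)\,d(u,v)$. The preprocessing and the error guarantee are as in Theorem~\ref{thm:main}.
\end{theorem}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:main} with parameters $4\eps$ and $c+1$, treating each edge as two arcs. It provides reachability, and distances up to $h=n^{4\eps}$. Set
\[
r=\lceil n^{3\eps}\rceil,\qquad k=\lceil4/\delta\rceil,\qquad \Delta=(k+2)r .
\]
Since $n^\eps$ exceeds every fixed power of $\log n$, we have
\begin{equation}\label{eq:slack}
2r+(\eta+1)\Delta\le\delta h/2 .
\end{equation}

Initially and after each update, draw a fresh set $S$ that contains each node independently with probability $(2c+3)(\ln n)/r$. In a component with more than $r$ nodes, every ball of radius $r$ has at least $r$ nodes. So with probability at least $1-1/n^{2c+1}$, we have $|S|=O(n\log n/r)$ and every node of such a component is within distance $r$ of $S$. If $S$ is too large, we skip the following steps and count this as an error.

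Using $n|S|$ queries, find for each node $v$ a node $\mu(v)\in S$ within distance $r$, if there is one. Using $|S|^2$ queries, build the unweighted graph $G_S$ on $S$ in which two nodes are adjacent when their distance is at most $\Delta$. Compute the estimates $\tilde d$ of~\cite{DHZ00} for $G_S$. These steps take time $\tilde O(n^2q_\eps^{O(1)}/r)=O(n^{2-\eps})$.

A query $(u,v)$ is answered exactly if $d(u,v)\le h$ or $d(u,v)=\infty$. Otherwise the component of $u$ and $v$ has more than $r$ nodes, and we return $2r+\Delta\,\tilde d(\mu(u),\mu(v))$. By the triangle inequality, this is at least $d(u,v)$.

For the upper bound, mark every $kr$-th node on a shortest path from $u$ to $v$, as well as both ends. The images under $\mu$ of consecutive marked nodes are at distance at most $\Delta$, so they are equal or adjacent in $G_S$. Hence $\tilde d(\mu(u),\mu(v))\le d(u,v)/(kr)+1+\eta$. By~\eqref{eq:slack} and $d(u,v)>h$, the answer is at most
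\[
\Big(1+\frac2k\Big)d(u,v)+2r+(\eta+1)\Delta\le(1+\delta)\,d(u,v).
\]

Each set $S$ is drawn after the graph for which it is used has been fixed. The samples are also independent of the random labels of Lemma~\ref{lem:graph}, so in that lemma they can be regarded as part of the adversary. A union bound over the updates gives the error guarantee.
\end{proof}

\section{Conclusions}

Polylogarithmic query time does not require quadratic update time for fully dynamic reachability, for short distances, or for approximate distances in unweighted undirected graphs. The same holds for exact weighted distances under insertions. In each case the quadratic cost came from evaluating a thin matrix product in full, and Theorem~\ref{thm:thin} avoids this.

The main question left open is whether polylogarithmic query time is compatible with update time $n^{2-\Omega(1)}$. Our construction stops short for a concrete reason. Each halving of the width divides the size of an instance by $N$, and with only a constant number of shared steps, $N$ must be at least a fixed power of the desired saving. So the logarithms of the width and of the saving have product $O(\log n)$. A splitting step that could reuse the same row and column coordinates over many rounds would remove this limit.

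It would also be interesting to combine Lemma~\ref{lem:minplus} with techniques for batches of deletions, such as those of~\cite{ACK17}, and so extend Theorem~\ref{thm:real} to the fully dynamic setting.

\end{document}
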